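\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Nearly quadratic nonobtuse triangulations of PSLGs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every planar straight line graph with $n$ vertices has a conforming
nonobtuse triangulation, and hence a conforming Delaunay triangulation,
with $O(n^2\log n)$ elements. For both problems the previous bound was
$O(n^{2.5})$, and the exponent $2$ cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is the following theorem.

\begin{thm} \label{main}
A planar straight line graph with $n$ vertices has a conforming
triangulation by $O(n^2\log n)$ right triangles.
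\end{thm}

Definitions appear in Section \ref{gabriel}. Informally, we may add new
vertices, the triangles must meet edge to edge, and each edge of the
graph must become a union of edges of the triangulation. The constant is
absolute. In particular, it does not depend on the angles or edge lengths
of the graph.

The existence of nonobtuse triangulations (all angles $\le 90^\circ$)
goes back to Burago and Zalgaller \cite{BZ} and to Baker, Grosse and
Rafferty \cite{BGR}. Bern, Mitchell and Ruppert \cite{BMR} proved that
$O(n)$ triangles suffice for a polygon. A planar straight line graph
(PSLG) is harder, because the meshes on the two sides of an edge must
agree. Any fixed angle bound below $180^\circ$ can then force
$\Omega(n^2)$ elements; see \cite{BE92} and Figure 1 of \cite{BisQ}.

Bishop \cite{BisQ} matched this lower bound for quadrilateral meshes with
optimal angles. For triangulations with angles at most $90^\circ+\theta$
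he obtained $O(n^2/\theta^2)$ elements \cite{BisN}, improving the angle
bounds of Mitchell \cite{Mit} and Tan \cite{Tan}. The limiting value
$90^\circ$ is the smallest angle bound for which the size can be
controlled by $n$ alone. There the best estimate has been the
$O(n^{2.5})$ of \cite{BisN}. This has also been the best estimate for
conforming Delaunay triangulations, for which Edelsbrunner and Tan
\cite{ET} had given an $O(n^3)$ upper bound and a quadratic lower bound.

Theorem \ref{main} shows that the correct exponent in both problems is
$2$. A factor of $\log n$ remains between the upper and lower bounds, and
we do not decide whether it is needed. Known reductions, recalled at the
end of the paper, give the following.

\begin{cor} \label{others}
For a PSLG with $n$ vertices, each of the following exists and has size
$O(n^2\log n)$:
\begin{enumerate}
\item a conforming triangulation that is Gabriel, and hence Delaunay;
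\item a conforming acute triangulation;
\item a point set whose Voronoi diagram covers the PSLG;
\item a conforming mesh of convex quadrilaterals, each with two opposite
right angles.
\end{enumerate}
\end{cor}

By \cite{BMR}, it suffices to subdivide the edges of a triangulation so
that no subdivision point lies in a disk having one of the new segments as
diameter. A point on one side of a thin triangle then forces a point
almost opposite to it on the other side. Thus points propagate along
paths, and the problem is to stop these paths. In a quadrilateral mesh a
path can be ended in one of the sinks of \cite{BisQ}. Here it has to be
bent, very slowly, until it closes up or joins another path. In
\cite{BisN} this is done inside $O(n)$ return regions. Each region starts
up to $O(\sqrt n)$ new paths, and each path has $O(n)$ steps, which
accounts for the exponent $2.5$.

We take the propagation paths, and the idea of bending them inside tubes,
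from \cite{BisN}. What is new is the way the tubes are chosen and counted.
A band of parallel paths that comes back to its starting edge returns
translated by some amount, which we call its shift. We call the band a
trap if the available bending exceeds either its width or its shift. The
proof of Theorem \ref{main} then has three parts:
\begin{enumerate}
\item a path entering a trap can be stopped in a single turn;
\item there is one measure on the plane, of mass $O(n\log n)$, such that
every band of small measure is a trap;
\item a greedy choice of $O(n\log n)$ paths, with $O(n)$ steps each, cuts
all bands into pieces of small measure.
\end{enumerate}
Most of the work is in (2). We show that a counterexample would have to be
almost a round circle about a tight cluster of vertices. Edges that point
at the cluster produce almost no shift. Since edges cannot cross, the
other edges must end nearby, and the shift can be charged to their
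endpoints.

Section \ref{gabriel} reduces the theorem to a statement about points on
edges. Section \ref{paths} introduces paths and tubes. Section \ref{traps}
defines traps and states (2) precisely. The measure is built in Section
\ref{measure}, and (2) is proved in Sections \ref{close}--\ref{shift}.
Section \ref{proof} carries out (3) and finishes the proof.

\section{Gabriel subdivisions} \label{gabriel}

A {\bf PSLG} consists of finitely many points (vertices) and finitely many
disjoint open segments (edges) that join vertices and contain no vertex. A
{\bf conforming triangulation} is an edge-to-edge triangulation of a
convex polygon whose vertices include those of the PSLG and whose edges
and vertices cover the PSLG.

A PSLG can be completed to a triangulation of its convex hull without new
vertices (if it lies on a line, first add one vertex off that line). So
from now on $\Gamma$ is a triangulation of a convex polygon with $n$
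vertices. Unless we say otherwise, ``vertex'', ``edge'' and ``triangle''
refer to $\Gamma$.

The {\bf weight} $\wt(X)$ of a planar set $X$ is the sum of the degrees of
the vertices in $X$. We put
$$ m=\max(6n,10^6), $$
so the total weight, which is twice the number of edges, is at most $m$.
We write $D(x,r)$ for the closed disk with center $x$ and radius $r$.
Angles are measured in radians.

The only outside result used in the proof of Theorem \ref{main} is the
following. It is due to Bern, Mitchell and Ruppert \cite{BMR} and is
stated in this form as Theorem 2.1 of \cite{BisN}.

\begin{thm} \label{BMR}
Let $X$ be a set of $N$ points on the boundary of a triangle $\Delta$,
including its corners. Consider the open disks whose diameters are the
segments into which $X$ cuts $\partial\Delta$. Assume that none of these
disks contains a point of $X$, and that no interior point of $\Delta$ is
in three of them. Then $\Delta$ has a triangulation by $O(N)$ right
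triangles whose vertices on $\partial\Delta$ are exactly the points of $X$
and the midpoints of the segments.
\end{thm}

The inscribed circle of a triangle $\Delta$ touches it at three
{\bf cusps}. A corner $v$ is at the same distance $R$ from the two
neighboring cusps, and $\Delta\cap D(v,R)$ is called a {\bf sector} with
center $v$ and radius $R$. The three disks $D(v,R)$ belonging to $\Delta$
are mutually tangent, and the straight sides of the three sectors cover
$\partial\Delta$.

Fix $\epsilon>0$ smaller than the radius of every sector. No estimate will
depend on $\epsilon$. A {\bf node} is a point of an edge at distance at
least $\epsilon$ from both endpoints. An {\bf arc} is the intersection of
a sector with a concentric circle of radius $r\in[\epsilon,R]$. Every arc
joins two nodes. A node on $\partial\Delta$ is an endpoint of exactly one
arc in $\Delta$, unless it is a cusp of $\Delta$, when there are two.

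\begin{lemma} \label{criterion}
Let $V$ be a finite set of nodes containing all the cusps. Suppose that
whenever $y\in V$ lies on one side of a sector of angle $\theta$, at
distance $r$ from the center, one of the following holds.
\begin{enumerate}
\item[(a)] The other side has a point of $V$ at distance $r$ from the
center.
\item[(b)] The other side has points of $V$ at distances $a$, $a+w$ and
$r'$ from the center, where $w>0$, $a\le r\le a+w$ and
$$ |r-r'|\le \frac{\theta^2a(a+w)}{5w}. $$
\end{enumerate}
Then $\Gamma$ has a conforming triangulation by $O(\#V)$ right triangles.
\end{lemma}

\begin{proof}
We apply Theorem \ref{BMR} to each triangle $\Delta$, using its corners
and $V\cap\partial\Delta$. The resulting triangulations agree along common
edges, so we need only check the hypotheses.

Each segment lies on a side of a single sector, so its disk is inside the
corresponding $D(v,R)$. The disks along one side are disjoint, so no point
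is in three disks. It remains to show that a point $y\in V$ on one side of
a sector is not in the disk of a segment on the other side. Let the
endpoints of that segment be at distances $r_1<r_2$ from $v$. The power of
$y$ with respect to the disk is
$$ r^2-(r_1+r_2)r\cos\theta+r_1r_2
   =(r_1+r_2)r(1-\cos\theta)-(r-r_1)(r_2-r). $$
This is nonnegative unless $r_1<r<r_2$. In that case (a) fails, so (b)
holds. Then $a\le r_1<r_2\le a+w$ and $r'\notin(r_1,r_2)$. Therefore
$$ (r-r_1)(r_2-r)\le|r-r'|(r_2-r_1)\le|r-r'|\frac{w\,r_2}{a+w}
   \le\frac{\theta^2}{5}\,a\,r_2 . $$
Since $1-\cos\theta\ge2\theta^2/\pi^2\ge\theta^2/5$ and $a\le r$, the
power is again nonnegative.
\end{proof}

\section{Propagation paths and tubes} \label{paths}

A {\bf path} is a finite sequence of directed arcs, each starting where
the previous one ends, such that consecutive arcs lie in different
triangles. Arcs meet edges at right angles, so a path is a $C^1$ curve. It
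meets the edges only at the endpoints $x_0,\dots,x_k$ of its arcs. At a
node that is not a cusp there is at most one way to continue a path.

The {\bf label} of $x_i$ is the pair consisting of the edge containing
$x_i$ and the unit tangent of the path there. There are at most $m$
labels. A {\bf loop} is a path in which $x_0$ and $x_k$ have the same
label and no other two of $x_0,\dots,x_k$ do. Note that a loop need not be
a closed curve. Loops have the following properties.
\begin{enumerate}
\item[(L1)] A loop has at most $m$ arcs, and no proper subpath of it is a
loop.
\item[(L2)] A loop crosses each sector at most once in each direction.
Hence at most $2\wt(X)$ of its arcs have centers in a given set $X$.
\item[(L3)] The angles of the arcs of a loop sum to at least $\pi$.
\end{enumerate}
The first two follow from the definition. For (L3), the loop returns to
the line it started from, so somewhere its tangent is parallel to that
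line, while at both ends the tangent is perpendicular to it.

Slide the initial point of a loop along its edge with unit speed, toward
the left of the loop, and keep the sequence of sectors fixed. Then every
node moves to the left with unit speed, and every radius changes at rate
$\pm1$. A family of loops $\gamma_t$, $0\le t\le w$, obtained in this way
is a {\bf tube} of {\bf width} $w>0$. We use the same letter $T$ for the
family and for its union. The {\bf sides} of $T$ are $\gamma_0$ and
$\gamma_w$, and the nodes of $\gamma_t$ are written $x_i(t)$.

Since $x_0(t)$ and $x_k(t)$ lie on the same edge and have the same
velocity,
\begin{equation} \label{shiftdef}
x_k(t)-x_0(t)=\delta\,x_0'(t)
\end{equation}
for a constant $\delta$, the {\bf shift} of $T$. Let $\theta_i$ be the
angle of the $i$th arc, which runs from $x_{i-1}(t)$ to $x_i(t)$, and let
$[a_i,a_i+w]$ be the range of its radius. The {\bf slack} of $T$ is
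$$ S=\sum_{i=1}^kS_i,\qquad S_i=\theta_i^2a_i(a_i+w). $$

\begin{lemma} \label{area}
Suppose $x$ lies on a loop $\gamma_t$ of $T$ that has length $L$. If
$0<\rho\le\max(w,L)$, then $T\cap D(x,\rho)$ has area at least
$\rho\min(\rho,w)/16$.
\end{lemma}

\begin{proof}
Let $b=\min(\rho,w)/2$. We can slide $\gamma_t$ by $b$ in at least one
direction without leaving the tube. A piece of an arc with angle $\theta$
and radius $r$ then sweeps out area
$\theta b(r\pm b/2)\ge\frac12\theta b\max(r,b)$, since $r\ge b$ when the
sign is negative. If $L\ge\rho/2$, slide a subcurve of length $\rho/2$
containing $x$. Otherwise $b=\rho/2$, and we slide the whole loop and use
(L3). In both cases we sweep out area at least $b\rho/4$ inside
$D(x,\rho)$, counted with multiplicity. By (L2) the multiplicity is at
most two almost everywhere.
\end{proof}

We will estimate shifts in a moving frame. Fix a point $o$ and parametrize
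a loop $x(\cdot)$ of $T$ by arc length on $[0,L]$. Let $\tau$, $\nu$ and
$\kappa$ be its unit tangent, left unit normal and signed curvature, and
set
$$ h=\langle x-o,\tau\rangle,\qquad p=\langle x-o,\nu\rangle. $$
Then $|x-o|^2=h^2+p^2$, and
\begin{equation} \label{frame}
h'=1+\kappa p,\qquad p'=-\kappa h,\qquad h(L)=h(0),\qquad p(L)-p(0)=\delta.
\end{equation}
On an arc with center $v$ the vector $x-v$ is perpendicular to $\tau$, so
there
\begin{equation} \label{offset}
h=\langle v-o,\tau\rangle,\qquad |h|\le|v-o|.
\end{equation}

\section{Traps} \label{traps}

A tube is a {\bf trap} if
$$ 5w\min(w,|\delta|)\le S. $$
The reason for the name is that a path entering a trap can be closed up or
steered into a side, using only the bending that Lemma \ref{criterion}(b)
allows.

\begin{lemma} \label{bend}
Let $T$ be a trap and let $t_0\in[0,w]$. There are
$t_1,\dots,t_k\in[0,w]$ with $|t_i-t_{i-1}|\le S_i/(5w)$ such that either
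$x_k(t_k)=x_0(t_0)$ or $t_k\in\{0,w\}$.
\end{lemma}

\begin{proof}
Let $t_k$ be the point of $[0,w]$ nearest to $t_0-\delta$. By
\eqref{shiftdef}, one of the two alternatives holds. Also
$|t_k-t_0|\le\min(w,|\delta|)\le S/(5w)$. Now take
$t_i-t_{i-1}=(t_k-t_0)S_i/S$.
\end{proof}

The next four sections prove our main estimate.

\begin{thm} \label{small}
There is an absolute constant $\eta>0$ with the following property. For
every $\Gamma$ there is a Borel measure $\mu$ on the plane, of total mass
$O(n\log n)$ and giving zero mass to every circle, such that every tube
$T$ with $\mu(T)\le\eta$ is a trap.
\end{thm}

\section{Clusters and the measure $\mu$} \label{measure}

The measure is a sum $\mu=\mu_1+\mu_2$. The first term is spread over
annuli around the vertices, and the second lives on the edges.

We group the vertices as in Kruskal's algorithm \cite{Kru}. Initially each
vertex is a {\bf cluster} by itself. Repeatedly merge two clusters at
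minimal distance, until one cluster is left. The {\bf scale} $q_M$ of a
merge $M$ is this distance, and its {\bf weight} $k_M$ is the smaller of
the weights of the two clusters. The scales are nondecreasing. The
clusters present after all merges of scale at most $q$ are called
{\bf $q$-clusters}. They are the components of the graph that joins
vertices at distance at most $q$, so they have diameter at most $mq$.

Every cluster has a {\bf leader}. A single vertex leads itself. At a
merge, the leader of the heavier cluster becomes the leader of the union
and the other leader is {\bf demoted}, with ties broken arbitrarily. Let
$dA$ denote area measure, and define
$$ d\mu_1(y)=\sum_M\sum_v k_M^{3/4}\,
   \mathbf 1\Big\{m^{-10}\le\frac{|y-v|}{q_M}\le m^{10}\Big\}\,
   \frac{dA(y)}{|y-v|^2}, $$
where $v$ runs over the leaders of the two clusters merged by $M$.

Let $J$ be the set of numbers $2^{(3/2)^l}$, $l=0,1,2,\dots$, that do not
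exceed the total weight. For a vertex $v$ and $j\in J$, let $R_j(v)$ be
the least $R\ge0$ with $\wt(D(v,R))\ge j$. Put
$$ A_v=\bigcup_{j\in J,\ R_j(v)>0}\big[\,j^{-3}R_j(v),\ j^3R_j(v)\,\big]. $$
For each edge $e$ and each endpoint $v$ of $e$, take the measure with
density $1/|y-v|$ with respect to length on $\{y\in e:|y-v|\in A_v\}$. The
sum of these measures is $\mu_2$. Both $\mu_1$ and $\mu_2$ vanish on
circles.

\begin{lemma} \label{mass}
The total mass of $\mu$ is $O(n\log n)$.
\end{lemma}

\begin{proof}
Fix $k\ge1$. Among all clusters that ever occur and have weight at least
$k$, the minimal ones under inclusion are disjoint, so there are at most
$m/k$ of them. A merge with $k_M\ge k$ joins two clusters that each
contain a minimal one, so there are at most $m/k$ such merges. Hence
$$ \sum_Mk_M^{3/4}\le\sum_{l\ge0}2^{3(l+1)/4}\,m2^{-l}=O(m). $$
Each term of $\mu_1$ has mass $40\pi k_M^{3/4}\log m$, so $\mu_1$ has mass
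$O(m\log m)$.

Each of the at most $m$ terms of $\mu_2$ has mass at most
$\sum_{j\in J}6\log j$. This is a geometric series whose largest term is
at most $6\log m$.
\end{proof}

For the rest of the proof of Theorem \ref{small}, suppose that $T$ is a
tube with $\mu(T)\le\eta$ which is not a trap. Thus
\begin{equation} \label{nontrap}
S<5w^2,\qquad S<5w|\delta|.
\end{equation}
We will reach a contradiction if $\eta\le10^{-5}$ is a small enough
absolute constant. Let $d>0$ be the distance from $T$ to the set of
vertices. The center of every arc is a vertex, so $a_i\ge d$ for all $i$.

\section{Tubes that pass close to a vertex} \label{close}

\begin{lemma} \label{whitney}
We have $d\ge w$.
\end{lemma}

\begin{proof}
Suppose $d<w$. Choose a vertex $o$ and a point $x\in T$ with $|x-o|=d$.

We claim that no vertex has distance from $o$ in $(dm^{-3},wm^3]$. If one
does, consider the merge at which the cluster containing $o$ first leaves
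$D(o,dm^{-3})$. Its scale $q$ satisfies $dm^{-4}\le q\le wm^3$, and one of
the two leaders involved, say $v$, lies in $D(o,dm^{-3})$. Let $\rho$ be
the point of $[d,w]$ nearest to $q$, so $m^{-3}\le\rho/q\le m^4$. By Lemma
\ref{area}, the set $(T\cap D(x,\rho))\setminus D(v,\rho/10)$ has area at
least $(\frac1{16}-\frac{\pi}{100})\rho^2$. Its points $y$ satisfy
$\rho/10\le|y-v|\le3\rho$. Hence $\mu_1(T)>1/300>\eta$. This proves the
claim.

By \eqref{nontrap}, $\theta_ia_i\le\sqrt S<3w$, so every arc in $T$ has
length at most $7w$. The loop $\gamma$ of $T$ through $x$ therefore lies
in $D(o,8mw)$. Call an arc of $\gamma$ near if its center is in
$D(o,dm^{-3})$, and far otherwise. By the claim, a far arc has radius at
least $wm^3/2$. In particular its radius is at most $2a_i$. By the
Cauchy--Schwarz inequality, the total length $F$ and total angle $\Phi$ of
the far arcs satisfy
$$ F\le2\sum\theta_ia_i\le2\sqrt{mS},\qquad \Phi\le\frac{2F}{wm^3}<1. $$
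By (L3) there is a near arc.

Use the moving frame with origin $o$. On near arcs $|h|\le dm^{-3}$ by
\eqref{offset}, and on far arcs $|h'|\le2$ by \eqref{frame}. So
$|h|\le dm^{-3}+2F$ on far arcs. Writing $\Theta=\sum\theta_i\ge\pi$, we
get
$$ |\delta|\le\int_\gamma|\kappa h|\le\Theta dm^{-3}+2F\Phi
   \le\Theta dm^{-3}+\frac{16S}{wm^2}. $$
On the other hand, $S\ge dw\sum\theta_i^2\ge dw\Theta^2/m\ge dw\Theta/m$.
Thus $w|\delta|\le17S/m^2$, which contradicts \eqref{nontrap}.
\end{proof}

\section{The remaining tubes are nearly round} \label{round}

From now on $\gamma=\gamma_{w/2}$ is the middle loop of $T$. Let
$x_0,\dots,x_k$ be its nodes, $\ell_i$ the length of its $i$th arc, and
$$ L=\sum\ell_i,\qquad s=\Big(\sum\ell_i^2\Big)^{1/2}. $$
Since $a_i\ge w$, we have $(a_i+w/2)^2\le\frac98a_i(a_i+w)$, so
$s^2\le\frac98S$. Together with \eqref{nontrap}, (L1) and (L3), this gives
\begin{equation} \label{basic}
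s<3w,\qquad s^2<6w|\delta|,\qquad w\le L\le\sqrt m\,s.
\end{equation}
Put $q=wm^{-4}$ and $\sigma=wm^{-3}$, so that $q$-clusters have diameter
at most $\sigma$. Let $B=D(x_0,201L)$.

\begin{lemma} \label{cluster}
There is a $q$-cluster $C_0$ such that the arcs of $\gamma$ with centers
outside $C_0$ have total angle at most $1/100$, and
\begin{equation} \label{light}
\sum_C\frac{\wt(C)^{3/4}}{\dist(C,\gamma)}\le\frac{c_1\eta}{w}.
\end{equation}
Here $c_1$ is an absolute constant, and the sum is over the $q$-clusters
$C\ne C_0$ that meet $B$.
\end{lemma}

\begin{proof}
All $q$-clusters meeting $B$ lie in a single $402L$-cluster. So, with at
most one exception, their leaders are demoted at merges with scales in
$(q,402L]$. Let $C_0$ be the exceptional cluster, or the empty set if
there is none.

Let $C\ne C_0$ be a $q$-cluster meeting $B$. Let $v$ be its leader and $M$
the merge that demotes $v$. The lighter cluster in that merge contains
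$C$, so $k_M\ge\wt(C)$. Put $r=\dist(C,\gamma)\in[w,201L]$, let
$x\in\gamma$ attain this distance, and let $\rho=\min(r,L)$. Then
$\rho\ge\max(w,r/201)$. By Lemma \ref{area}, $T\cap D(x,\rho)$ has area at
least $\rho w/16$. Its points $y$ satisfy $w\le|y-v|\le3r$, so
\eqref{basic} shows that they lie in the annulus attached to $(M,v)$. This
term of $\mu_1$ therefore gives $T$ mass at least
$$ \wt(C)^{3/4}\,\frac{\rho w}{144r^2}\ge\frac{\wt(C)^{3/4}\,w}{c_1r},
   \qquad c_1=144\cdot201. $$
Different clusters $C$ use different terms of $\mu_1$, and \eqref{light}
follows.

By (L2) and the Cauchy--Schwarz inequality, the arcs centered in $C$ have
total length at most $s\sqrt{2\wt(C)}$. Their radii are at least
$\dist(C,\gamma)$. Summing over the clusters in \eqref{light}, these arcs
have total angle at most $3\sqrt2\,c_1\eta$. This is at most $1/200$ if
$\eta$ is small. Arcs centered outside $B$ have radius at least $200L$, so
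their total angle is also at most $1/200$. Finally, (L3) shows that $C_0$
is not empty.
\end{proof}

Call an arc of $\gamma$ {\bf central} if its center is in $C_0$. Fix
$o\in C_0$, use the moving frame with origin $o$, and define
$$ P=\max_\gamma|p|,\qquad K=\frac{P^2}{s^2},\qquad
   W=\wt\big(D(o,20P)\setminus C_0\big). $$

\begin{lemma} \label{circle}
If $\eta$ is small enough, then:
\begin{enumerate}
\item $P\ge w$. Along $\gamma$ the function $p$ has constant sign, and
$$ 0.999P\le|p|\le|x-o|\le1.01P. $$
\item $\wt(C_0)\ge K$ and $W\le10^{-4}K^{2/3}$.
\item Some $x_i$ lies on an edge that joins $C_0$ to a vertex outside
$D(o,20P)$.
\item $L\le14P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On a central arc $|h|\le\sigma$, and $|p|$ differs from the radius by
at most $\sigma$. The radius is at least $3w/2$, so $P\ge w$ and
$m\sigma\le10^{-12}P$.

Since $h(L)=h(0)$, we may regard the arcs as cyclically ordered. At both
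ends of a maximal run of noncentral arcs we have $|h|\le\sigma$.
Integrating $h'=1+\kappa p$ shows that the length of the run is at most
$2\sigma$ plus $P$ times its total angle. So the noncentral arcs have
total length at most $2m\sigma+P/100\le P/90$. The same equation now gives
$$ |h|\le\sigma+P/90+P/100\le P/40 $$
on all of $\gamma$. Since $p'=-\kappa h$, the total variation of $p$ is at
most $\pi m\sigma+P/4000\le P/1000$. This proves (1).

(2) The central arcs have total angle at least $\pi-1/100$ and radii at
least $0.99P$, so their total length is at least $3P$. By the
Cauchy--Schwarz inequality there are at least $9K$ of them, and (L2) gives
$\wt(C_0)\ge K$. Also $L\ge3P$, so $D(o,20P)\subset B$. A cluster meeting
$D(o,20P)$ is within $22P$ of $\gamma$. Since $u\mapsto u^{3/4}$ is
subadditive, \eqref{light} and \eqref{basic} give
$$ W^{3/4}\le22c_1\eta P/w\le66c_1\eta\sqrt K. $$
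We require $66c_1\eta\le10^{-3}$, and (2) follows.

(3) Each central arc starts on an edge with exactly one endpoint in $C_0$,
and at most two arcs start on the same edge. So there are more than $4K$
such edges. At most $W$ of them have their other endpoint in $D(o,20P)$.
We have $K\ge w^2/s^2>1/9$, so $W<K$ by (2). This proves (3).

(4) Let $e$ be the edge in (3), and $o'$ its endpoint in $C_0$. By (1),
the argument of $x-o'$ is monotone along $\gamma$, with speed
$|\langle x-o',\nu\rangle|/|x-o'|^2\ge0.95/P$. If $L>14P$, the argument
changes by more than $4\pi$. Then $\gamma$ crosses $e$ twice in the same
direction strictly between its ends, which a loop cannot do.
\end{proof}

\section{The shift of a nearly round tube} \label{shift}

For $0\le i\le k$, let $e_i$ be the edge containing $x_i$. Let $h_i$ be
the value of $|h|$ at $x_i$. This is the distance from $o$ to the line
through $e_i$. Let $d_i$ be the smaller of $P/2$ and the distance from
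$x_i$ to the nearer endpoint of $e_i$. Put
$$ \lambda=\frac{s^2}{1000w}. $$
From \eqref{basic} and $P\ge w$ we get
\begin{equation} \label{lambda}
\max\Big(2\sigma,\frac{P}{1000K}\Big)\le\lambda\le\frac P{100}.
\end{equation}
Call the index $i$ {\bf radial} if $d_i=P/2$ and $h_i\le\lambda$. Let $I$
be the set of indices that are not radial. By Lemma \ref{circle}(3) there
is at least one radial index.

We first bound the shift in terms of the indices in $I$. Then we show that
each of them contributes to $\mu_2(T)$.

\begin{lemma} \label{sobolev}
$\displaystyle |\delta|\le84\lambda+24s^2\sum_{i\in I}\frac1{d_i}$.
\end{lemma}

\begin{proof}
We start by showing that for all $i$ and $j$,
\begin{equation} \label{nocross}
|h_i-h_j|\le\frac{3P\,|x_i-x_j|}{\min(d_i,d_j)}.
\end{equation}
Let $\phi\in[0,\pi/2]$ be the angle between the lines through $e_i$ and
$e_j$. If $\phi>0$, the lines meet at a point that is not interior to both
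edges. Say it is not interior to $e_i$, so that it is at least $d_i$ from
$x_i$. Then $d_i\sin\phi\le|x_i-x_j|$. Thus in every case
$\sin\phi\le|x_i-x_j|/\min(d_i,d_j)$. The two lines have unit normals
differing by at most $2\sin\phi$, so
$|h_i-h_j|\le|x_i-x_j|+2.02P\sin\phi$. Since $d_i\le P/2$, this implies
\eqref{nocross}.

Inequality \eqref{nocross} is a pointwise gradient bound of the kind
introduced by Haj{\l}asz. What follows is a discrete version of his
Sobolev inequality \cite{Haj} in dimension one with exponent $1/2$, which
we prove directly. Set $\ell_0=\ell_{k+1}=0$ and
$$ b_i=\ell_i+\ell_{i+1},\qquad Q=\sum_{i\in I}\frac{b_i}{\sqrt{d_i}}. $$
Let $i\in I$. By symmetry we may suppose there is a radial index greater
than $i$. Let $i^*$ be the first one. Put $i_0=i$, and let $i_{l+1}$ be
the first index after $i_l$ with $d_{i_{l+1}}\ge d_{i_l}$. This sequence
reaches $i^*$, because $d_{i^*}=P/2$ is the largest possible value, and we
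stop it there. If $i_l\le j<i_{l+1}$, then $j\in I$ and
$d_{i_l}\ge\max(d_i,d_j)\ge\sqrt{d_id_j}$. Apply \eqref{nocross} to each
pair $i_l,i_{l+1}$, bounding distance by length along $\gamma$. Adding the
results gives
$$ h_i\le\lambda+3P\sum_{i\le j<i^*}\frac{\ell_{j+1}}{\sqrt{d_id_j}}
   \le\lambda+\frac{3PQ}{\sqrt{d_i}}. $$

On a central arc $|h|\le\sigma\le\lambda$. If the $i$th arc is not
central, its angle is at most $1/100$. Each of its unit tangents is then a
combination of the two end tangents with coefficients in $[0,1]$, so
\eqref{offset} gives $|h|\le h_{i-1}+h_i$ on this arc. Hence
$$ \int_\gamma|h|\le\lambda L+\sum_{i=0}^kb_ih_i
   \le3\lambda L+3PQ^2\le42\lambda P+3PQ^2. $$
By \eqref{frame}, $(h^2+p^2)'=2h$, and so
$\delta\,(p(0)+p(L))=2\int_\gamma h$. Since $|p(0)+p(L)|\ge P$, we obtain
$|\delta|\le84\lambda+6Q^2$. Finally $\sum b_i^2\le4s^2$, so
$Q^2\le4s^2\sum_{i\in I}1/d_i$.
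\end{proof}

\begin{lemma} \label{endpoint}
If $i\in I$, then $e_i$ has an endpoint $v$ with $\lambda<|v-o|\le10P$ and
$|x_i-v|\le24d_i$.
\end{lemma}

\begin{proof}
If $d_i<P/2$, take the endpoint nearer to $x_i$ and use Lemma
\ref{circle}(1). Otherwise $d_i=P/2$ and $h_i>\lambda$, and any endpoint
in $D(o,10P)$ will do. Suppose there is none. Then $e_i$ contains the
whole intersection of its line $\Lambda$ with $D(o,10P)$. Since
$h_i>\sigma$, the cluster $C_0$ lies strictly on one side of $\Lambda$.
Let $H$ be the closed half-plane on the other side. A point of a central
arc is joined to $C_0$ by a segment lying in one triangle and in
$D(o,10P)$. Such a segment cannot cross $e_i$. So no central arc meets the
interior of $H$.

Start at $x_i$ and follow $\gamma$, forward or backward, in the direction
that points into $H$. If we reach an end of $\gamma$, we jump to the other
end, where the tangent is the same, and continue. Until we meet a central
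arc our direction changes by at most $1/100$, so we keep moving away from
$\Lambda$. The jump does not take us out of $H$: it runs along $e_0$
inside $D(o,10P)$, and $e_0$ is either equal to $e_i$ or disjoint from it.
Thus the first central arc we meet enters the interior of $H$, a
contradiction.
\end{proof}

\begin{lemma} \label{pay}
If $i\in I$, the segment $\{x_i(t):0\le t\le w\}$ has $\mu_2$-measure at
least $w/(48d_i)$.
\end{lemma}

\begin{proof}
Let $v$ be as in Lemma \ref{endpoint}. By \eqref{lambda}, the disk
$D(v,\lambda/2)$ misses $C_0$ and lies in $D(o,20P)$, so its weight is at
most $W$. In particular $W\ge1$, and Lemma \ref{circle}(2) gives
$10^6\le K\le\wt(C_0)$. So there is $j\in J$ with $j\le K<j^{3/2}$. Then
$W<j\le\wt(C_0)$. Since $C_0\subset D(v,11P)$, it follows that
$$ \frac{P}{2000K}\le\frac\lambda2\le R_j(v)\le11P. $$
By \eqref{basic} and Lemma \ref{whitney}, each point $y$ of the segment
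satisfies
$$ \frac{P}{3\sqrt K}\le w\le|y-v|\le2|x_i-v|\le48d_i\le24P. $$
Hence $|y-v|/R_j(v)$ lies between $1/(33\sqrt K)$ and $48000K$. This range
is inside $[K^{-2},K^2]\subset[j^{-3},j^3]$, so $|y-v|\in A_v$. Thus
$\mu_2$ has density at least $1/(48d_i)$ on a segment of length $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
The mass of $\mu$ was bounded in Lemma \ref{mass}. For our tube $T$,
\eqref{basic} and Lemma \ref{sobolev} give
$$ \frac16<\frac{w|\delta|}{s^2}\le0.084+24\sum_{i\in I}\frac w{d_i}, $$
so $\sum_{i\in I}w/d_i>1/300$. No edge occurs more than three times among
$e_0,\dots,e_k$. Therefore Lemma \ref{pay} gives
$$ \mu_2(T)\ge\frac1{3\cdot48\cdot300}>10^{-5}\ge\eta. $$
This is the desired contradiction.
\end{proof}

\section{The proof of Theorem \ref{main}} \label{proof}

We build a set $V$ satisfying the hypotheses of Lemma \ref{criterion} in
three steps, and verify those hypotheses in a fourth.

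\medskip
{\bf Step 1: Seeds.}
Let $Z$ be a finite set of nodes, called {\bf seeds}. At first $Z$
consists of the cusps and the nodes at distance $\epsilon$ from an
endpoint of their edge, so $\#Z=O(n)$. We will only add to it. Let $V(Z)$
be the set of nodes that can be reached from a seed along at most $2m$
consecutive arcs.

A seed is an endpoint of at most four arcs, and any other node is an
endpoint of at most two. So a shortest chain of arcs leading away from $Z$
is determined by its first arc and its length. It follows that
$\#V(Z)\le9m\,\#Z$, and that at most $4\,\#Z$ arcs join $V(Z)$ to a node
outside $V(Z)$.

Call a loop {\bf marked} if all its nodes are in $V(Z)$. By (L1), a loop
is marked as soon as one of its nodes is within $m$ arcs of a seed. Call a
tube {\bf free} if none of its loops $\gamma_t$ with $0<t<w$ is marked.

Every unmarked loop belongs to a free tube whose two sides are marked.
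Indeed, we can slide the loop in either direction until some radius
reaches $\epsilon$ or the radius of its sector. At that moment the loop
contains a seed, so it is marked. Only finitely many positions are marked,
and we stop at the first one in each direction.

\medskip
{\bf Step 2: Making every free tube a trap.}
Let $\mu$ and $\eta$ be as in Theorem \ref{small}. We define a measure
$\tilde\mu$ on the set of directed arcs. A Borel set of arcs that cross a
given sector in a given direction receives the $\mu$-measure of its union.
This measure has no atoms. All but finitely many points lie in at most two
sectors, so the total mass of $\tilde\mu$ is at most four times that of
$\mu$.

We now regard a tube $T$ as a set of directed arcs, and write $T_i$ for
the set of $i$th arcs of its loops. By (L2) the $T_i$ are disjoint. Also
$\tilde\mu(T)\ge\mu(T)$.

As long as there is a free tube with $\tilde\mu$-measure greater than
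$\eta$, do the following. Narrow it to a tube $T$ with
$\tilde\mu(T)=\eta$, and say that $T$ is selected. Cut $T$ lengthwise into
four tubes of measure $\eta/4$, its quarters. Add to $Z$ the initial nodes
of the five loops that bound the quarters.

\begin{lemma} \label{greedy}
A selected tube $T$ meets the union of the previously selected tubes in a
set of $\tilde\mu$-measure at most $\eta/2$.
\end{lemma}

\begin{proof}
Let $U$ be selected before $T$, and suppose $T_i\cap U_j$ has positive
measure. Since $T$ is free when it is selected, a loop $\gamma_t$ of $T$
with $0<t<w$ contains no cusp. For the same reason, it shares no node with
the five loops bounding the quarters of $U$. The second fact implies
$T_i\subset U'_j$ for a single quarter $U'$ of $U$. The first implies that
a path sharing a directed arc with $\gamma_t$ agrees with $\gamma_t$, in
both directions, until one of them ends. Hence
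$$ T_{i+l}\subset U'_{j+l} $$
for every integer $l$ for which both sides are defined.

This gives a block of consecutive sets $T_{i+l}$ of total measure at most
$\eta/4$. The block contains the first or the last of the sets
$T_1,\dots,T_k$. Otherwise a loop of $U$ would be a proper subpath of
$\gamma_t$, contrary to (L1). So, as $U$, $i$ and $j$ vary, all the blocks
are contained in the union of the longest initial block and the longest
final block. That union has measure at most $\eta/2$.
\end{proof}

Each selection thus covers new measure at least $\eta/2$. The process
stops after $O(n\log n)$ selections, and then $\#Z=O(n\log n)$. Now every
free tube has $\mu(T)\le\eta$, and is a trap by Theorem \ref{small}. From
here on $Z$ is fixed.

\medskip
{\bf Step 3: Stopping the paths.}
Take an arc that leads from $V(Z)$ to a node $y\notin V(Z)$, and continue
it as a path. Outside $V(Z)$ there are no cusps, so the continuation is
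unique. Stop as soon as the path reaches $V(Z)$, or reaches the boundary
of the polygon, or repeats a label among its nodes from $y$ onward. One of
these happens within $m$ further arcs. In the first two cases, keep all
the nodes of the path.

Otherwise the path ends with an unmarked loop that starts at $y$ or later.
By Steps 1 and 2, this is a loop $\gamma_{t_0}$ of a trap with marked
sides. Keep the nodes of the path up to and including $x_0(t_0)$. Replace
the remaining ones by
$$ x_1(t_1),\ \dots,\ x_k(t_k), $$
with the $t_i$ given by Lemma \ref{bend}. The last of these nodes either
equals $x_0(t_0)$ or belongs to $V(Z)$.

Do this independently for each of the at most $4\,\#Z$ arcs leaving
$V(Z)$. Let $V$ consist of $V(Z)$ and all the nodes obtained. Then
$$ \#V=O(m\,\#Z)=O(n^2\log n). $$

\medskip
{\bf Step 4: Checking the hypotheses.}
Let $y\in V$, and consider a sector with $y$ on one of its sides. If
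$y\in V(Z)$, then the other end of every arc at $y$ is in $V$, so Lemma
\ref{criterion}(a) holds.

Otherwise $y$ was added in Step 3, and it is not a cusp. The sectors
containing $y$ are then exactly the ones that its path crosses just before
and just after $y$. (A boundary node lies in only one sector, and a final
node $x_k(t_k)=x_0(t_0)$ is treated as $x_0(t_0)$.) If the crossing in
question was not altered, then (a) holds again. If it was, then the sector
is the $i$th sector of a trap, and $y$ is one of the nodes
$x_{i-1}(t_{i-1})$ and $x_i(t_i)$. Both of these are in $V$, and their
distances from the center differ by at most $S_i/(5w)$. Since the sides of
the trap are marked, both sides of the sector have points of $V$ at
distances $a_i$ and $a_i+w$ from the center. So (b) holds.

Lemma \ref{criterion} now gives a conforming triangulation by
$O(n^2\log n)$ right triangles, and Theorem \ref{main} is proved. \qed

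\begin{proof}[Proof of Corollary \ref{others}]
We use three known facts, all recorded in Section 1 of \cite{BisN}. First,
a nonobtuse triangulation is Gabriel, meaning that no vertex lies in an
open disk having an edge as diameter, and hence it is Delaunay. Second, a
conforming nonobtuse triangulation with $N$ elements can be converted to a
conforming acute one with $O(N)$ elements, by the constructions of Maehara
\cite{Mae} or Yuan \cite{Yuan}. Third, its edges are covered by the
Voronoi diagram of some set of $O(N)$ points \cite{Sal}. These give
(1)--(3). For (4), join the circumcenter of each triangle in (2) to the
midpoints of its sides.
\end{proof}

The logarithm enters the proof only through Lemma \ref{mass}. If the
measure in Theorem \ref{small} can be replaced by one of total mass $N$,
then Steps 1--4 produce $O(n^2+nN)$ triangles. Is there always such a
measure with $N=O(n)$? If so, the worst case size of both nonobtuse and
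conforming Delaunay triangulations is exactly of order $n^2$.

\end{document}
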